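# Defining affine algebraic sets by $n-1$ equations in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be any field of characteristic zero and let $n\ge 4$. We prove that every algebraic set in $\mathbb A^n_k$ without isolated points is the zero set of $n-1$ polynomials. This lowers the bound of Storch and Eisenbud–Evans by one, and is best possible. On a smooth affine variety $X$ of dimension $n$ over $\bar k$, we determine exactly which closed sets of codimension at least two are defined by $n-1$ equations. The obstruction lies in $CH_1(X)_{\mathbb Q}$, and it vanishes when all components have dimension at least two. We also prove the local analogue, and give an application to positively graded domains.

## 1. Introduction

We start from a problem that goes back to Kronecker: how many equations are needed to define an algebraic set? For an ideal $I$, let $\operatorname{ara}(I)$ be the least number of elements which generate $I$ up to radical. The classical bound is the following.

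**Theorem 1.1** ([St], [EE]). *If $B$ is a Noetherian ring of dimension $n-1$, then $\operatorname{ara}(I)\le n$ for every ideal $I\subset B[T]$.*

Banerjee [Ba, §6.2] obtained the bound $n$ for ideals of height at least two in a positively graded domain of dimension $n\ge3$ whose degree zero part has positive dimension. By Krull's theorem, an isolated point of $V(I)$ forces $n$ equations. One is thus led to ask whether isolated points are the only obstruction.

**Question 1.2.** Is every algebraic set in $\mathbb A^n_k$ without isolated points defined by $n-1$ equations?

For curves, this is the set-theoretic complete intersection problem. Ferrand [Fe], Szpiro [Sz], Boratyński [Bo] and Mohan Kumar [MK] solved it for local complete intersection curves. Cowsik and Nori [CN] solved it for curves in positive characteristic, using the Frobenius map. Lyubeznik [Ly] answered Question 1.2 affirmatively in positive characteristic, and for local complete intersections. In characteristic zero, with arbitrary singularities, we prove the following [Corollary 5.4].

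**Theorem 1.3.** *Let $k$ be a field of characteristic zero and let $n\ge4$. Every algebraic set in $\mathbb A^n_k$ without isolated points is the zero set of $n-1$ polynomials over $k$.*

There is no condition on the dimension of the set, and $k$ need not be algebraically closed. The local form [Theorem 5.2] explains the Hartshorne–Lichtenbaum vanishing $H^n_I(R)=0$ by actual equations.

**Theorem 1.4.** *Let $R$ be a complete regular local ring of dimension $n\ge4$ containing $\mathbb Q$. If $\dim R/I\ge1$, then $\operatorname{ara}(I)\le n-1$.*

### 1.1. The precise obstruction on a smooth affine variety

On other varieties there is a further obstruction. Earlier work concerns local complete intersection curves; see [Ze], [MZ] and the references there. We obtain a criterion for arbitrary singularities and dimensions [Theorem 5.3].

**Theorem 1.5.** *Let $X$ be a smooth affine variety of dimension $n\ge4$ over an algebraically closed field of characteristic zero. Let $V\subset X$ be closed of codimension at least two. Then $V$ is defined by $n-1$ equations if and only if both of the following hold.*

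1. *$V$ has no isolated points.*
2. *Some $1$-cycle on $V$, with positive coefficient along each one-dimensional component of $V$, is zero in $CH_1(X)_{\mathbb Q}$.*

*In particular, $n-1$ equations suffice if every component of $V$ has dimension at least two.*

Our method does not apply when $n=3$ [Remark 4.2], and it says nothing about projective varieties.

### 1.2. The method

We place a singular curve on an auxiliary surface where it is a principal divisor. We complete this surface to a complete intersection with three parts, and choose a function on each part. We then perturb the last equation so that the three functions glue. An induction passes from curves to arbitrary sets.

Gluing by means of smoothing parameters at nodes is modelled on the theory of line bundles on degenerating curves [Ra], [BR]. The link between set-theoretic equations and local class groups of surfaces is classical; see [HP]. Lyubeznik's theorem also builds on the case of curves, and we claim no priority for the idea of such an induction.

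### 1.3. Layout of the article

Section 2 collects the results we quote, with two consequences. Section 3 proves the gluing statement, and Section 4 applies it to curves. The main theorems are proved in Section 5. Section 6 contains applications.

### 1.4. Convention

Rings are commutative and Noetherian, and $k$ is a field of characteristic zero. For a local scheme $W$, we write $W^\circ$ for the punctured spectrum.

A *general* element of $s_0+M$ is $s_0$ plus a general $k$-linear combination of finitely many generators of the module $M$. Suppose that $M$ generates a vector bundle of rank $r$ on a smooth variety. We use two forms of Bertini's theorem:

- The zero scheme of a general element is smooth of the expected dimension, and is transversal to finitely many given smooth subvarieties.
- Any $r-1$ general elements are linearly independent outside a closed set of codimension at least two.

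## 2. Preliminaries

**Definition 2.1.** Let $X=\operatorname{Spec}A$ be a smooth affine variety of dimension $n$ over $k$.

1. We say that $A$ satisfies **(F)** if every stably free $A$-module of rank $n-1$ is free.
2. A closed set $V\subset X$ is *balanced* if it satisfies conditions (1) and (2) of Theorem 1.5.

Polynomial rings satisfy (F) by the Quillen–Suslin theorem. If $k=\bar k$ and $n\ge3$, then (F) always holds, by Fasel, Rao and Swan [FRS].

**Theorem 2.2** (Ferrand–Szpiro; see [Ma, Chapter 6]). *Let $I\subset A$ be a local complete intersection ideal of height at least two with $\dim A/I\le1$. There is a local complete intersection ideal $J$ with $I^2\subset J\subset I$, such that $I/J$ is an invertible $A/I$-module and $J/J^2$ is free over $A/J$.*

**Theorem 2.3** (Boratyński, Murthy [Mu, Theorem 2.2]). *Let $I\subset A$ be a local complete intersection ideal of height $c$ with $I=(x_1,\dots,x_c)+I^2$. There is a projective module $P$ of rank $c$ which maps onto $(x_1,\dots,x_{c-1})+I^{(c-1)!}$ and satisfies $[P]-[A^c]=-[A/I]$ in $K_0(A)$.*

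The next statement is a case of Tougeron's implicit function theorem [To, III.3].

**Theorem 2.4.** *Let $\Phi=(\Phi_1,\dots,\Phi_r)$ be a sequence in $k[[x_1,\dots,x_n]]$, with $r\le n$. Let $\mathfrak d$ be the ideal of $r\times r$ minors of its Jacobian matrix, and let $\mathfrak b$ be a proper ideal. If $\Phi'_i-\Phi_i\in\mathfrak d^2\mathfrak b$ for all $i$, then $\Phi'(x)=\Phi(x+\xi)$ for some $\xi_1,\dots,\xi_n\in\mathfrak b$.*

Our first lemma removes an unwanted curve.

**Lemma 2.5.** *Let $A$ be as in Definition 2.1 and satisfy (F). Suppose that $V(F_1,\dots,F_{n-1})=V\sqcup C'$ with $V$ and $C'$ closed. Assume that $C'$, with the induced scheme structure, is empty or is a curve whose class in $CH_1(X)_{\mathbb Q}$ is zero. Then $V$ is defined by $n-1$ equations.*

*Proof.* Put $c=n-1$. Write $(F_1,\dots,F_c)=J\cap J'$, where $J$ and $J'$ are comaximal and define $V$ and $C'$. The curve $C'$ is a local complete intersection with trivial normal bundle. By Riemann–Roch [Fu, §18.3], the Chern character of $A/J'$ is $[C']=0$. Hence $[A/J']$ is torsion in $K_0(A)$. Replacing $F_1$ by $F_1^m$ multiplies this class by $m$, so we may assume that it is zero.

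Choose $\zeta\in J$ with $1-\zeta\in J'$. Then $\zeta(1-\zeta)\in(F_1,\dots,F_c)$. We obtain a homomorphism
$$Q=k[x_1,\dots,x_c,y_1,\dots,y_c,z]\big/\big(\textstyle\sum x_iy_i-z(1-z)\big)\longrightarrow A,\qquad x_i\mapsto F_i,\quad z\mapsto\zeta .$$
It carries $\mathfrak j=(x_1,\dots,x_c,z)$ to $J$, and $\mathfrak j'=(x_1,\dots,x_c,1-z)$ to $J'$. The Koszul complex of the $x_i$ gives $[Q/\mathfrak j]+[Q/\mathfrak j']=0$.

Let $P$ be the $Q$-module which Theorem 2.3 attaches to $\mathfrak j$. The $F_i$ form a regular sequence along $C'$, so
$$[P\otimes A]-[A^c]=[A/J']=0 .$$
By (F), the module $P\otimes A$ is free. It maps onto an ideal with the same radical as $J$. ∎

**Definition 2.6.** Let $R=k[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$, and let $I$ be a radical ideal with $\dim R/I=1$. Let $z$ be a $1$-cycle with positive coefficients and support $V(I)$. A sequence $\Phi=(\Phi_1,\dots,\Phi_{n-2})$ in $I$ *carries* $z$ if:

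1. there is $G\in I$ such that $\sqrt{(\Phi,G)}=I$ and $R/(\Phi,G)$ has cycle $z$;
2. $R/(\Phi)$ is regular at the minimal primes of $I$.

Such a sequence also carries every positive multiple of $z$.

**Lemma 2.7.** *If $\Phi$ carries $z$, there is an $N$ such that every $\Phi'$ with $\Phi'_i-\Phi_i\in\mathfrak m^NI$ carries $z$.*

*Proof.* Let $J=(\Phi,G)$, and choose $l\ge1$ with $I^l\subset J$. By (2) and the Jacobian criterion, $\mathfrak d+I$ contains a power of $\mathfrak m$. Choose $N$ with $\mathfrak m^N\subset\mathfrak m^2(\mathfrak d^2+I^l)$.

Apply Theorem 2.4 with $\mathfrak b=\mathfrak m^2I$. It gives an automorphism $\sigma$ of $R$, inducing the identity on $R/I$, such that $\Phi'_i-\sigma(\Phi_i)\in\mathfrak m I^{l+1}$. As $I^l\subset\sigma(J)$, Nakayama's lemma gives $(\Phi',\sigma(G))=\sigma(J)$. This ideal has cycle $z$. Condition (2) holds because $\Phi'_i\equiv\sigma(\Phi_i)\bmod I^2$. ∎

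## 3. Gluing functions on a reducible surface

In this section $(D,\mathfrak m)$ is a complete Cohen–Macaulay local $k$-domain of dimension three, and $W=\operatorname{Spec}D$. We assume that $W^\circ$ is regular. A closed point $q\in W^\circ$ is a curve in $W$. Its residue field $\kappa(q)$ has a normalized discrete valuation, denoted $\operatorname{val}$.

Fix $\Phi\in\mathfrak m$ whose divisor on $W^\circ$ is a sum $\sum S_i$ of regular divisors meeting transversally. A point lying on two of the $S_i$ is called a *node*. Fix also a finite set $C$ of closed points of $\bigcup S_i$, none of which is a node.

**Definition 3.1.** A *compatible system* consists of a meromorphic function $G_i$ on each $S_i$, subject to two conditions.

1. Away from the nodes, the $G_i$ are regular and vanish only on $C$. We call $z=\sum_{c\in C}\operatorname{ord}_c(G_i)\,c$ the *divisor* of the system.
2. At each node $q$, the two parts through $q$ can be named $S_i,S_j$ so that the following holds. Write $\Phi=UU'$, where $U$ and $U'$ are local equations of $S_i$ and $S_j$. Then
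$$G_i=\alpha\,U'^{-s_q},\qquad G_j=\beta\,U^{s_q}$$
for an integer $s_q\ge1$ and units $\alpha,\beta$ at $q$.

The element $\gamma_q=\alpha(q)/\beta(q)\in\kappa(q)^*$ does not depend on the factorization $\Phi=UU'$.

It is essential that the constant $L$ below is independent of the system.

**Proposition 3.2.** *There is an integer $L$, depending only on $(W,\Phi,C)$, with the following property. Let $(G_i)$ be a compatible system with divisor $z$. Suppose that for every node*
$$\gamma_q=\epsilon_q^{\,s_q}\quad\text{with}\quad \epsilon_q\in\kappa(q),\ \ \operatorname{val}(\epsilon_q)\ge L .$$
*Then there are $\Phi',G\in D$ such that $V(\Phi')^\circ$ contains $C$, it is regular at the points of $C$, and the divisor of $G$ on it is $z$.*

*Proof.* **Step 1: a model, and the constant $L$.** We use resolution of singularities in the form which does not alter the simple normal crossing locus [Hi], [Te]. It gives the blow-up $Y\to W$ of an $\mathfrak m$-primary ideal $\mathfrak a$, with $Y$ regular, such that the exceptional divisor and the closures $\tilde S_i$ of the $S_i$ form a simple normal crossing divisor. Write $\mathfrak a\mathcal O_Y=\mathcal O(-E)$, so that $-E$ is ample. Write $\operatorname{div}\Phi=\tilde S+D_0$, where $\tilde S=\sum\tilde S_i$ and $D_0$ is exceptional.

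The $\tilde S_i$ meet one another exactly along the closures $\Gamma_q$ of the nodes. Each $\Gamma_q$ is the spectrum of a discrete valuation ring. Its closed point $o_q$ lies on a single exceptional component $E_q$, which it meets transversally. Let $a_q$ be the multiplicity of $E_q$ in $E$. After blowing up more closed points, we may assume that the closures of the points of $C$ are regular, disjoint from each other, and disjoint from the $\Gamma_q$. Let $\tilde C$ be their union.

Choose $N\ge1$ such that
$$H^1(\tilde S\cap E,\mathcal O(-jE))=0\quad\text{for all } j\ge N. \tag{3.1}$$
Put $\mathcal J_q=\mathcal I_{\tilde C}\prod_{q'\ne q}\mathcal I_{\Gamma_{q'}}^2$. By Serre vanishing there is $j_0$, with $j_0E\ge D_0+NE$, such that the restriction
$$H^0(Y,\mathcal J_q(-jE-iE_q))\to H^0(\Gamma_q,\mathcal O(-jE-iE_q)) \tag{3.2}$$
is surjective for all $q$, all $j\ge j_0$ and all $0\le i<a_q$. We take $L=j_0\max a_q$.

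**Step 2: the perturbation.** Write $\operatorname{val}(\epsilon_q)=ja_q+i$ with $0\le i<a_q$. Lift $\epsilon_q$ through (3.2) to an element $\epsilon^{(q)}\in H^0(Y,\mathcal O)=D$. This element generates $\mathcal O(-jE-iE_q)$ at $o_q$. Put
$$\Phi'=\Phi-\sum_q\epsilon^{(q)} .$$
Let $S'\subset Y$ be the zero scheme of $\Phi'$ as a section of $\mathcal O(-D_0)$. Then $S'\setminus E=V(\Phi')^\circ$, and
$$S'\cap NE=\tilde S\cap NE .$$
Call this common subscheme $S_N$. In particular, $S'$ contains no exceptional component.

**Step 3: a Cartier divisor on $S'$.** The closed points of $S'$ are those of $\tilde S$. At each such point $o$ we define a meromorphic function $\tau_o$ on $S'$ and a unit $\theta_o$ on $S_N$.

Suppose first that $o$ lies on only one $\tilde S_i$, with local equation $u$. If $o\in\tilde C$, write $\mathcal I_{\tilde C,o}=(u,w)$. The local equation of $S'$ differs from $u$ by an element of $\mathfrak m_o(u,w)$. So $\tilde C$ is the divisor of $w$ on $S'$, and $S'$ is regular along it. Whether or not $o$ lies on $\tilde C$, we can write
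$$G_i=\theta_o\tau_o\quad\text{on }\tilde S_i .$$
Here $\theta_o$ is a unit, and $\tau_o$ is a Laurent monomial in the local equations of the exceptional components and, if $o\in\tilde C$, in $w$. We regard $\tau_o$ as a function on $Y$, and restrict it to $S'$.

Now let $o=o_q$. Choose regular parameters $t,u,v$ defining $E_q,\tilde S_i,\tilde S_j$, with $\Phi=t^duv$. Put $s=s_q$ and $N'=Na_q$. Write $\epsilon^{(q)}=t^{d+\ell}\rho$, with $\rho$ a unit. There are units $\theta_i$ on $\tilde S_i$ and $\theta_j$ on $\tilde S_j$, and integers $h,h'$, such that
$$G_i=\theta_i\,t^hv^{-s},\qquad G_j=\theta_j\,t^{h'}(u/\rho)^s .$$
Compute $\gamma_q$ with $U=u$ and $U'=t^dv$. The equation $\gamma_q=\epsilon_q^s$ then says precisely that
$$h-h'=\ell s\qquad\text{and}\qquad\theta_i=\theta_j\ \text{ on }\Gamma_q .$$
Hence $\theta_i$ and $\theta_j$ glue to a unit $\theta_o$ on $S_N=V(uv,t^{N'})$.

The equation of $S'$ at $o$ has the form
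$$uv-t^{N'}Q=t^\ell\rho,\qquad Q\in(u,v)^2 .$$
Regard the left side as a quadratic form in $u,v$. By Hensel's lemma it factors modulo $t^{\ell+N'}$. So on $S'$ we have $u'v'=t^\ell\rho'$, where $u',v',\rho'$ are congruent to $u,v,\rho$ modulo $t^{N'}$. Put
$$\tau_o=t^h\,v'^{-s}=t^{h'}(u'/\rho')^s .$$
At the other points of $\tilde S_i\cap E$ near $o$, the function $v'$ is a unit. At the other points of $\tilde S_j\cap E$ near $o$, the function $u'$ is a unit.

It follows that, on sufficiently small neighbourhoods, the quotients $\tau_o/\tau_{o'}$ are units on $S'$. They satisfy
$$\tau_o/\tau_{o'}=\theta_{o'}/\theta_o\quad\text{on }S_N .$$
Thus the $\tau_o$ define a Cartier divisor $\mathcal D$ on $S'$, equal to $z$ away from $E$. The $\theta_o$ trivialize the line bundle $\mathcal M=\mathcal O(\mathcal D)$ on $S_N$.

**Step 4: $\mathcal M$ is trivial.** There are exact sequences
$$0\to\mathcal M(-(j+1)E)\to\mathcal M(-jE)\to\mathcal O_{\tilde S\cap E}(-jE)\to0 .$$
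By Serre vanishing, (3.1) and descending induction on $j$, we get $H^1(S',\mathcal M(-NE))=0$. So the trivializing section lifts from $S_N$ to $S'$. The lift vanishes nowhere, because all closed points lie on $E$.

We obtain a regular function on $V(\Phi')^\circ$ with divisor $z$. As $D/(\Phi')$ has depth two, this function comes from some $G\in D$. ∎

## 4. Curves

**Theorem 4.1.** *Let $I\subset R=k[[x_1,\dots,x_{n-1},y]]$ be a radical ideal with $\dim R/I=1$, where $n\ge4$. Let $z=\sum z_bC_b$ be a cycle with positive coefficients on all branches of $C=V(I)$. Then some positive multiple of $z$ is carried by a sequence in $I$.*

*Proof.* Let $\prod_b k_b[[t]]$ be the normalization of $R/I$. After a general linear change of coordinates, $y$ has the least order $e_b$ among the coordinates on each branch. Moreover, $x_1$ generates $\prod k_b((t))$ over $k((y))$. Choose $t$ so that $y=c_bt^{e_b}$ with $c_b\in k_b^*$.

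Every element of $\prod k_b[[t]]$ of sufficiently high order comes from $\mathfrak m^2$. After a further change of coordinates we may therefore assume that $x_i$ is given on $C_b$ by a polynomial $\xi_{ib}\in t^{e_b}k_b[t]$, and that $x_1$ is still a generator.

In Steps 1–3 we work with algebraic varieties. We shrink $\mathbb A^n$ around the origin when necessary, and so we may ignore finite sets of other points.

**Step 1: a surface $T$ on which $z$ is principal.** Choose an integer $a$ larger than all $e_b$ and all $\deg\xi_{1b}$. Put $\delta_{1b}=t^a$ and $\delta_{ib}=0$ for $i\ge3$. Choose $\delta_{2b}\in t^{e_b}k_b[t]$ so that $(\delta_{2b})_b$ generates $\prod k_b(t)$ over $k(t^a)$. Let
$$B=\prod_b k_b[t,y],\qquad g_0=(y-c_bt^{e_b})_b\in B .$$
Define $k[x_1,\dots,x_{n-1},y]\to B$ by
$$x_i\longmapsto\Big(\delta_{ib}+y\,\frac{\xi_{ib}-\delta_{ib}}{c_bt^{e_b}}\Big)_b ,$$
except that we add $y\,g_0\,\beta$ to the image of $x_3$, with $\beta\in B$ general.

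The curve $g_0=0$ maps to a curve whose germ at the origin is $C$. The curve $y=0$ maps birationally onto a reduced plane curve $\Delta$ in the hyperplane $H=V(y)$.

The image of $x_1$ is monic in $t$, so $B$ is finite over $k[y,x_1]$. By Nakayama's lemma, $x_2$ generates $B$ over this ring at the prime $(y)$. It therefore does so at all but finitely many primes of height one.

Let $\mathfrak p$ be one of the exceptional primes. The fibre $B\otimes\kappa(\mathfrak p)$ is a product of quotients of discrete valuation rings. As the characteristic is zero, its algebra generators form a dense open subset. In this fibre $y$ is a unit. The quotient of the fibre by $g_0$ is $0$ or $\kappa(\mathfrak p)$, by our choice of $x_1$. So the constants and the multiples of $yg_0$ span the fibre. Adding a constant does not affect the property of being a generator. Hence, for general $\beta$, the element $x_3$ generates all the exceptional fibres.

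Consequently $\operatorname{Spec}B$ maps onto a surface $T\subset\mathbb A^n$, isomorphically outside a finite set. Away from the origin, $T$ is smooth and meets $H$ transversally along $\Delta$. The function
$$g=\big((y-c_bt^{e_b})^{z_b}\big)_b$$
has divisor $z$ on $T$.

**Step 2: a threefold $W$ containing $T$.** The ideal of $\Delta$ in $H$ is $(q_1,\dots,q_{n-2})$, where $q_1(x_1,x_2)$ is its plane equation and $q_j=x_{j+1}$ for $j\ge2$. This ideal agrees with the image of $I_T$ away from the origin. So there is $\nu\ge2$ such that all $x_1^\nu q_j$ and all $q_j^\nu$ lie in $I_T+(y)$. For general $\omega_j\in k$, put
$$p_j=x_1^\nu q_j-q_{j+1}^\nu-\omega_jq_1^\nu\qquad(1\le j\le n-3),$$
and let $W_H\subset H$ be the zero scheme of the $p_j$.

Where $q_1\neq0$, it is a smooth surface by Bertini's theorem. Its intersection with $V(q_1)$ is $\Delta$ as a set. Along $\Delta\setminus0$ it is smooth, since the $dp_j=x_1^\nu dq_j$ are independent there.

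At a generic point of $\Delta$, the function $q_{n-2}$ is a uniformizer on $W_H$. The equations give, successively for $j=1,2,\dots$, the relations $\operatorname{ord}q_j=\nu\operatorname{ord}q_{j+1}$. Hence
$$\operatorname{ord}_\Delta q_1=\nu^{n-3}\quad\text{on }W_H. \tag{4.1}$$

Choose general lifts $\Phi_j\in I_T$ of the $p_j$; the lifts of $p_j$ form a coset of $yI_T$. Let $W=V(\Phi_1,\dots,\Phi_{n-3})$. It is a threefold which is smooth away from the origin, for the following reasons.

- Off $H\cup T$, this is Bertini's theorem.
- Along $H$, it follows from the smoothness of $W_H$.
- Along $T\setminus H$, we have $n-3$ general sections of a conormal bundle of rank $n-2$. They are independent outside a finite set.

**Step 3: two more surfaces.** On $W\setminus0$, let $\mathcal L=\mathcal O(T)$, with canonical section $u_0$. Fix a basis of $\mathcal L$ at the generic points of $\Delta$. There, $u_0$ and $y$ are regular parameters of $W$.

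Choose $\pi\in I_T$ with $\pi\equiv q_1^\nu\bmod y$, and put $K=2\nu^{n-2}-2>0$. By (4.1), at these generic points $\pi/u_0$ is a unit times $u_0^{K/2}$ modulo $y$. Squaring, we get
$$\pi^2/u_0^2=\lambda u_0^K+\mu_0y ,$$
where $\lambda$ is a unit and $\mu_0$ vanishes on $\Delta$.

The line bundles $\mathcal L$ and $\mathcal L^{-2}$ are globally generated, since $W\setminus0$ is quasi-affine. For each of them, the values of its sections at the generic points of $\Delta$ form an $\mathcal O_{\Delta,0}$-submodule of $\prod k_b(t)$ containing a non-zero divisor. Such a submodule contains all elements of sufficiently high order. Also $g$ is non-zero, of positive order, on every branch of $\Delta$.

So for some integer $r>0$ there are sections $u_1$ of $\mathcal L$ and $\sigma$ of $\mathcal L^{-2}$, with values $-g^r/\lambda$ and $-\lambda g^r$ at the generic points of $\Delta$. Put $u_2=\pi^2/u_0^2+y\sigma$, a section of $\mathcal L^{-2}$. At these points $u_2=\lambda u_0^K+\mu y$, with $\mu$ a unit, and
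$$-\mu^{K+1}u_1^K/\lambda=g^{r(2K+1)}\quad\text{on }\Delta. \tag{4.2}$$

Add to $u_1$ a general section vanishing on $\Delta$. Then add to $u_2$ the product of $y^2$ and a general section. This does not affect (4.2). Put
$$S_0=T,\qquad S_1=V(u_1),\qquad S_2=V(u_2).$$
As sets, $S_2\cap H=\Delta$, since $u_0^2u_2\equiv q_1^{2\nu}\bmod y$. At the generic points of $\Delta$, the surface $S_2$ is smooth and transversal to $S_0$, and $u_1$ is a unit. Bertini's theorem applies elsewhere.

We conclude that, away from the origin, $S_0+S_1+S_2$ is a simple normal crossing divisor, and $S_1$ and $S_2$ miss $C$. Its equation $\Phi=u_0u_1u_2$ is a function on $W\setminus0$. It extends to $W$, which is Cohen–Macaulay.

**Step 4: the functions.** Complete at the origin. We are now in the setting of Section 3. Let $L$ be the constant of Proposition 3.2. For even positive integers $M$ and $m$, define
$$G_0=\frac{g^m\,y^{-MK}}{u_1^2u_2}\ \text{ on }S_0,\qquad G_1=u_0^2u_2\ \text{ on }S_1,\qquad G_2=\frac{y^Mu_0}{u_1}\ \text{ on }S_2 .$$
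These are functions, because the powers of $\mathcal L$ cancel. On both $S_0$ and $S_2$, the function $y$ vanishes only at $\Delta$. The $G_i$ form a compatible system with divisor $mz$, and the data at the nodes are as follows.

| node | $U$ | $U'$ | $s_q$ | $\gamma_q$ |
|---|---|---|---|---|
| in $S_0\cap S_1$ | $u_0$ | $u_1u_2$ | $2$ | $g^my^{-MK}$ |
| in $S_2\cap S_1$ | $u_2$ | $u_0u_1$ | $1$ | $y^M$ |
| in $S_0\cap S_2$, not in $\Delta$ | $u_0$ | $u_1u_2$ | $1$ | $g^my^{-MK-M}$ |
| in $\Delta$ | $u_0$ | $u_1u_2$ | $MK+1$ | $g^{m+Mr(2K+1)}$ |

The first three rows are immediate. For the last, we have $y=U'/(\mu u_1)$ on $S_0$ and $y=-\lambda U^K/\mu$ on $S_2$. Hence
$$G_0=g^m(\mu u_1)^{MK}u_1^{-1}\,U'^{-(MK+1)},\qquad G_2=(-\lambda/\mu)^Mu_1^{-1}\,U^{MK+1} ,$$
and (4.2) gives the stated value of $\gamma_q$.

First fix an even $M\ge L$. The integer $MK+1$ is odd. So there are arbitrarily large even $m$ with
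$$m+Mr(2K+1)\equiv0\pmod{MK+1}.$$
For such $m$, every $\gamma_q$ is an $s_q$-th power in $\kappa(q)$. In the second row the root has valuation at least $M\ge L$. In the other rows it has valuation at least $L$ once $m$ is large, because $\operatorname{val}(g)>0$.

Proposition 3.2 now gives $\Phi'$ and $G$. After lifting $\Phi'$ to $R$, the sequence $(\Phi_1,\dots,\Phi_{n-3},\Phi')$ carries $mz$. ∎

**Remark 4.2.** The hypothesis $n\ge4$ provides the coordinate $x_3$ in Step 1. In three-space, the surface $T$ would have curves of self-intersection.

**Theorem 4.3.** *Let $X=\operatorname{Spec}A$ be a smooth affine variety of dimension $n\ge4$ over $k$. Let $z=\sum z_bC_b$ be a $1$-cycle with positive coefficients. Then some positive multiple of $z$ is the cycle of a local complete intersection curve.*

*Proof.* Let $I$ be the ideal of the reduced curve $C=\bigcup C_b$. Apply Theorem 4.1 in the completed local ring at each singular point of $C$. We may use the same multiple $mz$ at all of these points.

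Choose $\Phi_1,\dots,\Phi_{n-2}\in I$ which approximate the resulting sequences as in Lemma 2.7, and are otherwise general. On the smooth locus of $C$ they are general sections of the conormal bundle, of rank $n-1$. So they are independent at every point of this locus. Thus $S=V(\Phi_1,\dots,\Phi_{n-2})$ is a smooth surface along it.

Let $Z$ be the curve without embedded points which agrees generically with the divisor $mz$ on $S$. It is a local complete intersection at the smooth points of $C$. At a singular point, Lemma 2.7 gives a complete intersection ideal $(\Phi_1,\dots,\Phi_{n-2},G)$ in the completed local ring, with cycle $mz$. This ideal and the ideal of $Z$ are both unmixed, and they agree at their minimal primes. Hence they are equal. ∎

## 5. Main theorems

The next proposition passes from a hypersurface section of $V$ to $V$ itself.

**Proposition 5.1.** *Let $A$ be $k[[x_1,\dots,x_n]]$, or the ring of a smooth affine variety of dimension $n$ over $k$. Let $I$ be a radical ideal, and let $V=V(I)$ have dimension at most $n-2$. Let $h_0\in A$ and $p_1,\dots,p_{n-2}\in I$. Assume that*

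1. *the $p_i$ generate $IA_{h_0}$;*
2. *$V_1=V\cap V(h_0)$ is defined by $n-1$ equations.*

*Then there are $F_1,\dots,F_{n-1}$ with $V(F_1,\dots,F_{n-1})=V\sqcup C'$. Here the scheme $C'$ is empty, or is a curve with zero class in $CH_1$.*

*Proof.* Let $V_1=V(f_1,\dots,f_{n-2},f)$. Subtract from each $f_i$ in turn a general constant multiple of $f$, and put $\mathfrak a=(f_1,\dots,f_{n-2})$. Off $V(f)$, each such equation lowers the dimension. So the components of $V(\mathfrak a)$ not contained in $V_1$ have dimension two, and
$$V\cap V(\mathfrak a)=V_1\sqcup\Sigma ,$$
where $\Sigma$ is a finite set of closed points on which $f$ does not vanish.

Accordingly, $A/(I+\mathfrak a)$ is a product of two rings. In the first, $h_0$ and $f$ are nilpotent. In the second, $f$ is a unit. Hence $h_0^a-f^a\in I+\mathfrak a+(f^{a+1})$ for large $a$. So there are $h,b\in A$ with
$$h\equiv h_0^a\bmod I,\qquad h\equiv f^a(1+bf)\bmod\mathfrak a .$$
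We may add to $b$ any element of $I$, changing $h$ accordingly. Thus we may assume that $1+bf$ vanishes on no component of $V(\mathfrak a)$. Then
$$V\cap V(h)=V_1,\qquad V(\mathfrak a,h)=V_1\sqcup C'',\qquad C''=V(\mathfrak a,1+bf).$$
The scheme $C''$ is disjoint from $V$. It is the divisor of a function on a surface, so its class is zero.

Each $f_i$ vanishes on $V\cap V(h)$. Choose $r$ and $g_i\in I^2$ with $g_i\equiv f_i^r\bmod h$. Put
$$F_i=g_i+hp_i\qquad(1\le i\le n-2).$$
By Nakayama's lemma, these elements generate $I$ at every point of $V\setminus V(h)$. Let $\mathfrak b=(F_1,\dots,F_{n-2}):I^\infty$. Then $V(\mathfrak b)\cap V\subset V(h)$, so $h^l\in I+\mathfrak b$ for some $l\ge 1$. Choose $F_{n-1}\in I$ with $F_{n-1}\equiv h^l\bmod\mathfrak b$.

All the $F_i$ vanish on $V$. Away from $V$ they generate the ideal $(F_1,\dots,F_{n-2},h^l)$. As $F_i\equiv f_i^r\bmod h$, this ideal defines a scheme $C'$ with support $C''$ and cycle $l\,r^{n-2}[C'']$. ∎

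Condition (1) is easy to arrange. Suppose that $e=\dim V\ge2$. At the generic points of the $e$-dimensional components, $I$ is generated by $n-e\le n-2$ elements. Hence:

$(*)$ *There is an $h_0$ satisfying (1) which vanishes on no $e$-dimensional component of $V$. It can be chosen to vanish on any given closed subset of $V$ of dimension less than $e$.*

**Theorem 5.2.** *Let $R=k[[x_1,\dots,x_n]]$ with $n\ge4$. If $\dim R/I\ge1$, then $\operatorname{ara}(I)\le n-1$.*

*Proof.* The components of codimension one are defined by a single element. We may multiply equations for the remaining components by this element. So assume that $e=\dim R/I\le n-2$, and use induction on $e$.

The case $e=1$ is Theorem 4.1. For $e\ge2$, choose a non-unit $h_0$ as in $(*)$. Then $V_1$ has dimension $e-1$, and Proposition 5.1 applies. The scheme $C'$ is empty, since $R$ is local. ∎

By Cohen's structure theorem, this proves Theorem 1.4. The next theorem contains Theorem 1.5.

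**Theorem 5.3.** *Let $X=\operatorname{Spec}A$ be a smooth affine variety of dimension $n\ge4$ over $k$, and suppose that $A$ satisfies (F). A closed set $V\subset X$ of codimension at least two is defined by $n-1$ equations if and only if it is balanced.*

*Proof.* Suppose that $V=V(f_1,\dots,f_{n-1})$. By Krull's theorem, $V$ has no isolated points. The section $(f_i)$ of the trivial bundle has a localized top Chern class in $CH_1(V)$ [Fu, §14.1]. This class maps to zero in $CH_1(X)$. Its coefficient along a one-dimensional component of $V$ is a positive length. Thus $V$ is balanced.

Conversely, let $V$ be non-empty and balanced, with cycle $z$. We use induction on $e=\dim V$.

**Case 1: $e=1$.** By Theorems 4.3 and 2.2, there is a local complete intersection ideal $J$ such that $J/J^2$ is free and $A/J$ has cycle $2mz$ for some $m\ge 1$. Lift a basis of $J/J^2$ to $F_1,\dots,F_{n-1}\in J$, and add general elements of $J^2$. Then $V(F_1,\dots,F_{n-1})=V\sqcup C'$, where $C'$ is empty or a curve. Its class is $-2m[z]$, which is zero in $CH_1(X)_{\mathbb Q}$. Now apply Lemma 2.5.

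**Case 2: $e\ge2$.** Choose $h_0$ as in $(*)$, vanishing on the support of $z$ and on all components of dimension less than $e$. Then $V_1=V\cap V(h_0)$ has dimension less than $e$ and has no isolated points.

We check that $V_1$ is balanced. If $e\ge3$, its one-dimensional components are components of $V$, so the cycle $z$ serves again. If $e=2$, add to $z$ a large multiple of the divisors of $h_0$ on the two-dimensional components of $V$. The result has the same class, and is positive along every component of $V_1$.

By induction, $V_1$ is defined by $n-1$ equations. Proposition 5.1 and Lemma 2.5 complete the proof. ∎

**Corollary 5.4.** *For $n\ge4$, every closed set in $\mathbb A^n_k$ without isolated points is defined by $n-1$ polynomials.*

*Proof.* As in Theorem 5.2, we reduce to sets of codimension at least two. The polynomial ring satisfies (F), and $CH_1(\mathbb A^n_k)=0$. Now apply Theorem 5.3. ∎

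## 6. Applications

### 6.1. Positively graded domains

For smooth graded domains we can lower the bound $n$ of [Ba] by one.

**Theorem 6.1.** *Let $A=\bigoplus_{i\ge0}R_i$ be a smooth graded affine $k$-domain of dimension $n\ge4$, with $k\subset R_0$ and $\dim R_0\le n-2$. Let $I$ be an ideal of height at least two such that $V(I)$ has no isolated points. Then $\operatorname{ara}(I)\le n-1$.*

*Proof.* The ring $R_0$ is a retract of $A$, so it is smooth. The Swan–Weibel map $A\to A[T]$, $\sum a_i\mapsto\sum a_iT^i$, is a homotopy from the projection onto $R_0$ to the identity. Therefore
$$CH_1(\operatorname{Spec}A)=CH^{n-1}(\operatorname{Spec}A)\cong CH^{n-1}(\operatorname{Spec}R_0)=0 .$$

By Lindel's theorem [Li], projective $A[T]$-modules are extended from $A$. The same homotopy then shows that projective $A$-modules are extended from $R_0$. As $n-1>\dim R_0$, Bass's cancellation theorem gives (F). Now apply Theorem 5.3. ∎

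### 6.2. The obstruction does occur

**Example 6.2.** Let $Y=\operatorname{Spec}B$ be a non-empty affine open subset of a smooth complex hypersurface of degree at least $n+1$ in $\mathbb P^n$, where $n\ge4$. By the theorems of Mumford [Mum] and Roitman [Ro], some point $p\in Y$ has infinite order in $CH_0(Y)$. Put $X=\operatorname{Spec}B[T]$, so that $CH_1(X)\cong CH_0(Y)$.

By Theorem 1.5, the line $\{p\}\times\mathbb A^1$ needs $n$ equations. So the hypothesis $\dim R_0\le n-2$ cannot be dropped from Theorem 6.1. In contrast, every irreducible surface in $X$, including those containing this line, is defined by $n-1$ equations.
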